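\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Coronae of fibred spaces and $\cZ$-structures on $\SL_n(\Z)$}
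\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $\cZ$-structure, in the sense of Bestvina, on $\SL_n$ over
the ring of integers of any number field. For $\SL_n(\Z)$ the boundary is
an iterated suspension of the Cantor set. For Hilbert modular groups the
structure is equivariant. The method is to attach the join of two coronae
to a space which is only fibred, and is not a metric product. It also shows
that torsion-free groups with $\cZ$-structures are closed under extensions,
and that virtually polycyclic groups admit $E\cZ$-structures.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a group acting properly, cocompactly and isometrically on a
proper metric space $X$. A compactification $\overline X=X\cup\partial X$
is a {\itshape $\cZ$-structure} on $G$ if $\overline X$ is an absolute
retract, $\partial X$ is a $\cZ$-set in $\overline X$, and the translates
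of each compact subset of $X$ form a null family in $\overline X$. It is an
{\itshape $E\cZ$-structure} if moreover the action extends to
$\overline X$. These notions are due to Bestvina \cite{Bes} and
Farrell--Lafont \cite{FL}, and Dranishnikov \cite{Dr} extended them to
groups with torsion. Bestvina asked whether every group with a finite
classifying space has a $\cZ$-structure. This paper answers his question
for the subgroups of finite index in $\SL_n(\Z)$.

Most known constructions rest on some form of non-positive curvature. They
cover hyperbolic groups \cite{BM}, CAT(0) groups, certain relatively
hyperbolic groups \cite{Da}, groups with suitable combings \cite{EW}, and
mapping class groups \cite{Ha}, \cite{DMS}. Non-uniform lattices of higher
rank are basic examples which these methods do not reach. Such a lattice
acts cocompactly only on a thick part of its symmetric space, and the
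horoballs which one has to remove overlap and are not small at infinity.
Goldfarb \cite{Go} built compactifications for certain arithmetic groups,
and Guilbault \cite{Gu} for large classes of groups with finite classifying
spaces, but in both cases without the nullity condition. To our knowledge,
no $\cZ$-structure was known on any irreducible non-uniform lattice in a
real semisimple Lie group of rank at least two. Our main theorem supplies
such structures.

\begin{theorem}\label{th:main}
Let $K$ be a number field, let $n\ge2$, and let $\Gamma$ be a subgroup of
finite index in $\SL_n(\cO_K)$.
\begin{enumerate}
\item The group $\Gamma$ admits a finite-dimensional $\cZ$-structure.
\item If $K$ has a real place, the boundary can be taken to be the join of
the Cantor set and $S^{d-2}$, where $d$ is the virtual cohomological
dimension of $\Gamma$. For $\SL_n(\Z)$ we have $d=n(n-1)/2$.
\item If $n=2$, these structures are $E\cZ$-structures.
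\end{enumerate}
\end{theorem}

For torsion-free $\Gamma$ this is a $\cZ$-structure in the original sense
of \cite{Bes}. We do not obtain equivariance for $n\ge3$, and we do not
treat other arithmetic groups such as $\mathrm{Sp}_{2g}(\Z)$.

The proof starts from an idea of Fukaya and Oguni \cite{FO}. They embed a
product into the join of compactifications of the factors, weighting each
coordinate by its relative size. The join of the coronae becomes a corona,
and the compactification is contracted by moving each factor at a speed
given by its weight. Tirel \cite{Ti} had earlier used joins to put
$\cZ$-structures on direct products. We extend the construction to a space
$X$ over a base $B$ (Theorem~\ref{th:join}). The fibres need to be
controlled only over compact subsets of $B$, because we measure size in the
fibre by an extremely slowly growing function. Rescalings of this kind
appear in \cite[Lemma 7.3]{FO}, \cite[Example 3.1]{Bes}, \cite{GMS} and
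\cite{GHP}.

The group $\SL_n(\Z)$ has no evident fibration, so we produce a
non-equivariant one. Restrict inner products on $\R^n$ to a hyperplane
containing no non-zero rational vector. This maps the symmetric space of
$\SL_n(\R)$ onto that of $\SL_{n-1}(\R)$, and the fibres are upper
half-spaces. In each fibre, the thin part is a union of tubes along the
rational subspaces of the boundary. We blow up these subspaces, and show by
a Diophantine estimate that the fibre retracts onto its thick part by a map
which is small at infinity.

The same join theorem applies to fibrations of algebraic origin. Controlled
$\cZ$-compactifications are recalled in Section~\ref{sec:cpt}.

\begin{theorem}\label{th:ext}
Let a group $G$ act simplicially and cocompactly on contractible locally
finite complexes $X$ and $B$, the action on $X$ being proper. Suppose that
$B$ has a controlled $\cZ$-compactification $B\cup\partial B$. Suppose also
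that the stabilizer of a vertex of $B$ has a torsion-free subgroup $N$ of
finite index which admits a $\cZ$-structure with boundary $Z$. Then $X$ can
be compactified to a $\cZ$-structure on $G$ with boundary
$Z\star\partial B$.

If in addition the action of $G$ extends to $B\cup\partial B$, the subgroup
$N$ is normal, and conjugation by each element of $G$ extends continuously
from $N$ to $Z$, then we obtain an $E\cZ$-structure.
\end{theorem}

\begin{corollary}\label{cor:ext}
\begin{enumerate}
\item Let $1\to N\to G\to Q\to1$ be exact, with $N$ and $Q$ torsion-free.
If $N$ and $Q$ admit $\cZ$-structures, then so does $G$.
\item Consider a finite graph of torsion-free groups with $\cZ$-structures
in which all edge inclusions have finite index. Its fundamental group
admits a $\cZ$-structure.
\item Torsion-free subgroups of finite index in $\SL_n(\cO_{K,S})$, for a
finite set of primes $S$, admit $\cZ$-structures.
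\item A virtually polycyclic group of Hirsch length $h$ admits an
$E\cZ$-structure with boundary $S^{h-1}$.
\end{enumerate}
\end{corollary}

Part (1) was known for direct products \cite{Ti}, for $Q=\Z$ \cite{GHP},
and without the nullity condition \cite{Gu}. Part (2) was known for graphs
of closed non-positively curved Riemannian manifolds \cite{GMS}.
Non-equivariant $\cZ$-structures on strongly polycyclic groups were given
in \cite{GHP}.

We proceed as follows. Section~\ref{sec:cpt} recalls coarse
compactifications and constructs the slowly growing functions. In
Section~\ref{sec:corona} we attach a join to a fibred space, and in
Section~\ref{sec:contr} we contract the result. Section~\ref{sec:red}
collects what we need from reduction theory. In Section~\ref{sec:fibre} we
fibre the symmetric space and compactify the fibre.
Section~\ref{sec:main} contains the proof of Theorem~\ref{th:main}, and
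Section~\ref{sec:ext} those of Theorem~\ref{th:ext} and
Corollary~\ref{cor:ext}.

\section{Coarse compactifications and gauges}\label{sec:cpt}
\subsection{Controlled $\cZ$-compactifications}
\begin{definition}
Let $X$ be a proper metric space and $\overline X=X\cup\partial X$ a
metrizable compactification. It is a {\itshape coarse compactification},
with {\itshape corona} $\partial X$, if $x_i\to\zeta\in\partial X$ and
$\sup_i d(x_i,x_i')<\infty$ imply $x'_i\to\zeta$. It is a
{\itshape controlled $\cZ$-compactification} if moreover $\partial X$ is a
$\cZ$-set, that is, some homotopy starting at the identity of $\overline X$
takes values in $X$ at all positive times.
\end{definition}

The visual compactification of a proper CAT(0) space is an example. Suppose
that $G$ acts properly, cocompactly and isometrically on $X$. Then
$\overline X$ is a coarse compactification if and only if the nullity
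condition holds. A $\cZ$-compactification of an absolute retract is an
absolute retract \cite[Section 3]{GM}. Its dimension is that of $X$, since
it admits maps into $X$ arbitrarily close to the identity. So to obtain a
$\cZ$-structure it suffices to find a controlled $\cZ$-compactification of
an absolute retract with such an action.

\subsection{Gauges}
\begin{definition}
A triple $(T,Z,F)$ is {\itshape admissible} if $T$ is a compact metric
space, $Z\subset T$ is closed, $F\subset T\setminus Z$, and there is a
homotopy $\kappa\colon T\times[0,\infty]\to T$ such that $\kappa_0$ is
constant, $\kappa_\infty$ is the identity, and $\kappa_t(T)\subset F$ for
$t<\infty$.

Let $\alpha$ be a homeomorphism of $Z$. A set $R\subset F\times F$ is
{\itshape asymptotic to $\alpha$} if every point of its closure in
$T\times T$ which has a coordinate in $Z$ lies on the graph of $\alpha$.
\end{definition}

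We allow $F\neq T\setminus Z$. We take the metric $\rho$ of $T$ to be
bounded by $1$, and use the maximum metric on $T\times T$. Functions with a
property like (1) below are used in \cite{Ti}.

\begin{lemma}\label{lem:gauge}
Let $(T,Z,F)$ be admissible. For each $a\in\N$, let
$R_{a,1}\subset R_{a,2}\subset\cdots$ be sets asymptotic to a homeomorphism
$\alpha_a$. After reparametrizing $\kappa$, there is a continuous function
$\sigma\colon T\to[1,\infty]$ with $\sigma^{-1}(\infty)=Z$ and the
following properties.
\begin{enumerate}
\item $\abs{\sigma(\kappa_t u)-\min\{\sigma(u),t\}}\le2$ for $u\in T$ and
$t<\infty$.
\item Let $j\ge\max\{a,2\}$ and $(u,u')\in R_{a,j}$. Then
$\abs{\sigma(u)-\sigma(u')}\le j$. If $\sigma(u)\ge j$, then $(u,u')$ is
within $2^{3-\sigma(u)}$ of the graph of $\alpha_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ is empty, take $\sigma=1$. Otherwise put $D(u):=\rho(u,Z)$,
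$\epsilon_1:=1$ and $t_0:=0$. Given $\epsilon_i$, choose $t_i>t_{i-1}+1$ so
that $\kappa_t$ moves points by less than $\epsilon_i/2$ for $t\ge t_i$. By
compactness we can then choose $0<\epsilon_{i+1}<\epsilon_i/2$ so that
\begin{itemize}
\item $D>\epsilon_{i+1}$ on $\kappa(T\times[0,t_i])$, and
\item for $a\le i+1$, each pair in $R_{a,i+1}$ having a coordinate with
$D\le\epsilon_{i+1}$ is within $\epsilon_i$ of the graph of $\alpha_a$.
\end{itemize}
Let $\sigma$ be the piecewise linear function of $D$ which equals $i$ when
$D=\epsilon_i$. Reparametrize $\kappa$ so that $t_i$ becomes $i$.

Let $t\in[i,i+1]$. Then $\sigma(\kappa_tu)\le i+2$, which gives (1) for
$i=0$. Let $i\ge1$. If $\sigma(u)\ge i$, then $D(\kappa_tu)<3\epsilon_i/2$,
so $\sigma(\kappa_tu)\ge i-1$. If $\sigma(u)<i$, then $D(\kappa_tu)/D(u)$
lies between $1/2$ and $3/2$, so $\sigma$ changes by at most $2$. This
proves (1).

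For (2), let $i$ be the integer part of $\max\{\sigma(u),\sigma(u')\}$. The
case $i<j$ is trivial. If $i\ge j$, then $(u,u')\in R_{a,i}$, so the pair
is within $\epsilon_{i-1}\le2^{2-i}$ of the graph. In particular both
values of $\sigma$ lie in $[i-1,i+1)$.
\end{proof}

\section{Corona of a fibred space}\label{sec:corona}
\subsection{The join theorem}
We write a point of a join $Z\star Z'$ as $\mu z\oplus\nu z'$, where
$\mu,\nu\ge0$ and $\mu+\nu=1$, and a coordinate of weight zero is
forgotten. We put $Z\star\emptyset=Z$ and $S^{-1}=\emptyset$.

\begin{theorem}\label{th:join}
Let $X$ and $B$ be proper metric spaces, where $B$ is contractible and has
a controlled $\cZ$-compactification $\overline B=B\cup\partial B$. Let
$(T,Z,F)$ be admissible. Let
\[
(f,p)\colon X\to F\times B,\qquad g\colon F\times B\to X
\]
be continuous, and let $H_s$, $0\le s\le1$, be a homotopy from the identity
of $X$ to $g\circ(f,p)$. Assume the following, for all compact
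$B_0\subset B$ and all $r>0$.
\begin{enumerate}
\item[(J1)] The map $p$ is bornologous, and $d(pg(u,b),b)$ and
$d(pH_sx,px)$ are uniformly bounded.
\item[(J2)] The map $f\colon p^{-1}(B_0)\to T\setminus Z$ is proper.
\item[(J3)] The following sets are asymptotic to the identity of $Z$:
\begin{gather*}
\{(fx,fx'):px\in B_0,\ d(x,x')\le r\},\\
\{(u,fg(u,b)):u\in F,\ b\in B_0\},\\
\{(fx,fH_sx):px\in B_0,\ 0\le s\le1\}.
\end{gather*}
\end{enumerate}
Then $X$ has a controlled $\cZ$-compactification with corona
$Z\star\partial B$.

Suppose moreover that a countable group $G$ acts isometrically on $X$ and
$B$, that the action on $B$ extends to $\overline B$, and that the
following holds.
\begin{enumerate}
\item[(J4)] For each $\gamma\in G$, the function $d(p\gamma x,\gamma px)$
is bounded, and there is a homeomorphism of $Z$ to which all the sets
$\{(fx,f\gamma x):px\in B_0\}$ are asymptotic.
\end{enumerate}
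Then the compactification can be chosen so that the action extends to it.
\end{theorem}

Here bornologous means that for each $r$, the distance $d(px,px')$ is
bounded over pairs with $d(x,x')\le r$. The proof occupies this section and
the next. For the first assertion we let $G$ be trivial.

\subsection{Embedding into the join}
The triple $(\overline B,\partial B,B)$ is admissible. For $\gamma\in G$
and $r\in\N$, the set $\{(b,b'):d(\gamma b,b')\le r\}$ is asymptotic to
$\gamma|_{\partial B}$. Apply Lemma~\ref{lem:gauge} to these sets, each
regarded as a constant sequence. We obtain a function $\tau$ and a
contraction $\kappa'$ on $\overline B$, and $\abs{\tau(b)-\tau(b')}$ is
bounded on each of the sets.

Put $B_j:=\{\tau\le j^2\}$, a compact subset of $B$. Substituting $B_j$ for
$B_0$ in the sets of (J3) and (J4), with $r\in\N$ and $\gamma\in G$, we get
countably many increasing sequences $(R_{a,j})_j$. Let $\sigma$ and
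$\kappa$ be given by Lemma~\ref{lem:gauge} for these. Following
\cite[Section 3]{FO}, we define
\[
\iota\colon F\times B\to T\star\overline B,\qquad
\iota(u,b):=\frac{\sigma(u)}{\sigma(u)+\tau(b)}\,u\oplus
\frac{\tau(b)}{\sigma(u)+\tau(b)}\,b.
\]
For $\zeta\in Z\star\partial B$ we write $(u_i,b_i)\to\zeta$ if
$\iota(u_i,b_i)\to\zeta$. This implies $\sigma(u_i)+\tau(b_i)\to\infty$.
Conversely, if this sum tends to infinity, then all accumulation points of
$\iota(u_i,b_i)$ lie in $Z\star\partial B$.

Let $X^+$ be the one-point compactification of $X$, and put
\[
\overline X:=\{(x,\iota(fx,px)):x\in X\}\cup
\bigl(\{\infty\}\times(Z\star\partial B)\bigr)
\subset X^+\times(T\star\overline B).
\]
By (J2), the function $\sigma(fx)+\tau(px)$ is proper on $X$. Hence
$\overline X$ is compact and metrizable, and contains $X$ as an open set. A
sequence $x_i\in X$ tends to $\zeta\in\partial X:=Z\star\partial B$ if and
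only if $(fx_i,px_i)\to\zeta$. Density of $X$ will follow from
Section~\ref{sec:contr}.

\subsection{Control at infinity}
\begin{lemma}\label{lem:control}
Fix $a\in\N$ and $\gamma\in G$. Suppose that
$(u_i,b_i)\to\mu z\oplus\nu\xi$, that $d(\gamma b_i,b'_i)$ is bounded, and
that $(u_i,u'_i)\in R_{a,j}$ whenever $b_i\in B_j$. Then
$(u'_i,b'_i)\to\mu\,\alpha_a(z)\oplus\nu\,\gamma\xi$.
\end{lemma}

\begin{proof}
Put $M_i:=\sigma(u_i)+\tau(b_i)$ and
$j_i:=a+2+\lceil\sqrt{\tau(b_i)}\,\rceil$. Then $j_i/M_i\to0$ and
$(u_i,u'_i)\in R_{a,j_i}$. So $\abs{\sigma(u_i)-\sigma(u'_i)}\le j_i$,
while $\tau(b_i)-\tau(b'_i)$ is bounded. Hence the weights of
$\iota(u'_i,b'_i)$ tend to $\mu$ and $\nu$. If $\nu>0$, then $b_i\to\xi$
and so $b'_i\to\gamma\xi$. If $\mu>0$, then $u_i\to z$ and
$\sigma(u_i)\ge j_i$ for large $i$. Lemma~\ref{lem:gauge} (2) now gives
$u'_i\to\alpha_a(z)$.
\end{proof}

Applying this to the four kinds of sets in (J3) and (J4), and using (J1),
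we obtain the four assertions below.

\begin{proposition}\label{prop:control}
Let $\zeta\in\partial X$.
\begin{enumerate}
\item If $x_i\to\zeta$ and $d(x_i,x'_i)$ is bounded, then $x'_i\to\zeta$.
\item If $(u_i,b_i)\to\zeta$, then $g(u_i,b_i)\to\zeta$.
\item The homotopy $H$ extends continuously to $\overline X$, fixing
$\partial X$ pointwise.
\item The action of $G$ extends continuously to $\overline X$.
\end{enumerate}
\end{proposition}

\section{Contracting the compactification}\label{sec:contr}
\subsection{Construction of $\Phi$}
We adapt the contraction of \cite[Section 5]{FO}. Let
$\omega\in\overline X$ have image $\mu u\oplus\nu b$ in
$T\star\overline B$. Put
\[
\Phi_t(\omega):=g(\kappa_{\mu t}u,\kappa'_{\nu t}b)\quad(0\le t<\infty),
\qquad\Phi_\infty:=H_1.
\]
Since $\kappa_0$ and $\kappa'_0$ are constant, $\Phi$ is well defined and
continuous on $\overline X\times[0,\infty)$, where it takes values in $X$.
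It is continuous on $X\times[0,\infty]$, because $\mu$ and $\nu$ are
positive on $X$.

\subsection{Continuity at $\partial X\times\{\infty\}$}
Let $\omega_i\to\zeta=\mu z\oplus\nu\xi$ and $t_i\to\infty$. As $H_1$ is
continuous, we may assume $t_i<\infty$. Let $\mu_iu_i\oplus\nu_ib_i$ be the
image of $\omega_i$. Put $M_i:=\min\{\sigma(u_i)+\tau(b_i),t_i\}$ if
$\omega_i\in X$, and $M_i:=t_i$ otherwise. Then $M_i\to\infty$, and
Lemma~\ref{lem:gauge} (1) gives
\[
\abs{\sigma(\kappa_{\mu_it_i}u_i)-\mu_iM_i}\le2,\qquad
\abs{\tau(\kappa'_{\nu_it_i}b_i)-\nu_iM_i}\le2.
\]
If $\mu>0$ then $\kappa_{\mu_it_i}u_i\to z$, and if $\nu>0$ then
$\kappa'_{\nu_it_i}b_i\to\xi$. Therefore
$(\kappa_{\mu_it_i}u_i,\kappa'_{\nu_it_i}b_i)\to\zeta$. By
Proposition~\ref{prop:control} (2), $\Phi_{t_i}(\omega_i)\to\zeta$.

\subsection{The $\cZ$-set property}
We concatenate $H$ and $\Phi$ at variable speed, as in
\cite[Lemma 3.1]{GM}. Let $\delta=\delta(\omega)$ be the minimum of $1/2$
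and the distance from $\omega$ to $\partial X$ in a metric on
$\overline X$. Define
\[
\Psi_s(\omega):=
\begin{cases}
H_{s/\delta}(\omega)&0\le s<\delta,\\
\Phi_{(1-s)/(s-\delta)}(\omega)&\delta\le s\le1.
\end{cases}
\]
This is continuous, since $H$ fixes $\partial X$ pointwise. We have
$\Psi_0=\mathrm{id}$ and $\Psi_s(\overline X)\subset X$ for $s>0$. Together
with Proposition~\ref{prop:control} (1) and (4), this proves
Theorem~\ref{th:join}.\qed

\section{Review of reduction theory}\label{sec:red}
For an archimedean place $v$ of $K$, let $\cS_v$ be the space of Euclidean
or Hermitian norms on $K_v^n$ with Gram determinant $1$. Then
$\SL_n(\cO_K)$ acts properly on the symmetric space $\cS:=\prod_v\cS_v$. We
fix an archimedean place $v_0$, real if possible, and put $k:=K_{v_0}$.

Let $W\subset K^n$ be a subspace with basis $w_1,\dots,w_m$, and put
$\eta:=w_1\wedge\dots\wedge w_m$. The {\itshape height} of $W$ at $x\in\cS$
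is
\[
h_W(x):=\prod_v\norm{\eta}_v^{[K_v:\Q_v]/[k:\R]}.
\]
At an archimedean place, $\norm{\cdot}_v$ is induced by $x$. At a finite
place, it is the largest absolute value of a coordinate, the absolute value
extending the usual $p$-adic one. By the product formula, $h_W$ does not
depend on the basis, and $h_0=h_{K^n}=1$. We have
$h_{\gamma W}(\gamma x)=h_W(x)$ for $\gamma\in\SL_n(\cO_K)$. We write
$\hgt(W)\ge1$ for the height at the standard norms.

The following facts are classical. See \cite{Sch}, \cite{St},
\cite{Gr}, and \cite[\S8]{Bo} for Mahler's criterion (R3).
\begin{enumerate}
\item[(R1)] Only finitely many $W$ have $\hgt(W)$ below a given bound. On a
compact subset of $\cS$, the ratio $h_W(x)/\hgt(W)$ lies between positive
constants independent of $W$.
\item[(R2)] $h_{W\cap W'}\,h_{W+W'}\le h_W\,h_{W'}$.
\item[(R3)] For $c>0$, the group $\SL_n(\cO_K)$ acts cocompactly on the set
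of $x$ such that $h_W(x)\ge c$ for all lines $W$.
\end{enumerate}

Let $\cW$ be the set of proper non-zero subspaces of $K^n$. With
$m=\dim W$, put
\[
\beta_W:=\log h_W+m(n-m),\qquad\beta:=\min_{W\in\cW}\beta_W,\qquad
X:=\{\beta\ge0\}.
\]
By (R1), $\beta$ is locally a minimum of finitely many smooth functions. We
give the thick part $X$ the metric restricted from $\cS$. By (R3), $\Gamma$
acts cocompactly on $X$. We call $W\in\cW$ {\itshape active} at $x$ if
$\beta_W(x)<\beta(x)+1/2$, and {\itshape minimal} at $x$ if
$\beta_W(x)=\beta(x)$. The next lemma is the usual convexity argument of
Stuhler and Grayson.

\begin{lemma}\label{lem:chain}
If $\beta(x)<1/2$, then the subspaces active at $x$ are totally ordered by
inclusion.
\end{lemma}

\begin{proof}
Suppose that $W$ and $W'$ are active and incomparable. Let $m,m',m''$ be
the dimensions of $W,W',W\cap W'$. By (R2),
\[
\beta_{W\cap W'}+\beta_{W+W'}
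\le\beta_W+\beta_{W'}-2(m-m'')(m'-m'')<2\beta-1.
\]
Since $\beta_0=\beta_{K^n}=0$, the left side is at least
$2\min\{\beta,0\}>2\beta-1$. This is a contradiction.
\end{proof}

\section{A fibration of the symmetric space}\label{sec:fibre}
\subsection{Coordinates}
Choose a $k$-linear form $\varphi$ on $k^n$ which vanishes at no non-zero
point of $K^n$. This is possible because $k$ has infinite dimension over
$K$. Put
\[
E:=\ker\varphi,\qquad A:=\varphi^{-1}(1),\qquad F:=A\times(0,\infty).
\]
Fix $\ell_0\in A$, and a basis of $E$ which together with $\ell_0$ has
determinant $1$. Let $B$ be the product of the space of Euclidean or
Hermitian norms on $E$ with Gram determinant $1$ and the spaces $\cS_v$,
$v\ne v_0$. It is a Hadamard manifold, possibly a point. We write
$\abs{\cdot}_b$ for the norm on $E$ given by $b\in B$.

Each norm in $\cS_{v_0}$ can be written uniquely as
\begin{equation}\label{eq:norm}
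\norm{w}^2=y^{-2/n}\bigl(\abs{w-\varphi(w)\ell}_b^2
+y^2\abs{\varphi(w)}^2\bigr),
\end{equation}
where $u=(\ell,y)\in F$. Here $\ell$ spans the line orthogonal to $E$. This
identifies $\cS$ with $F\times B$ as a manifold. We denote the two
projections by $f$ and $p$. We write $\abs{u}$ for the standard norm of
$u\in k^n\times\R$. It is bounded away from zero on $F$.

\begin{lemma}\label{lem:bounded}
The map $p$ is bornologous. For compact $B_0\subset B$ and $r>0$ there is
$C$ such that, if $b\in B_0$ and $d((u,b),(u',b'))\le r$, then
$\abs{u-u'}\le C\min\{y,y'\}$.
\end{lemma}

\begin{proof}
A bound on the distance between two norms is equivalent to a bound on their
ratio. Restrict both norms to $E$ and compare determinants. We see that
$y/y'$, and hence $\abs{\cdot}_b/\abs{\cdot}_{b'}$, is bounded above and
below in terms of $r$. Evaluating both norms at $\ell'$ gives
$\abs{\ell-\ell'}_b\le Cy$.
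\end{proof}

For $W\in\cW$, let $W_k$ be its span in $k^n$. By the choice of $\varphi$,
the affine space $A_W:=A\cap W_k$ is non-empty. Let $\pi_W$ be the point of
$A_W$ nearest to $\ell$ with respect to $\abs{\cdot}_b$, and put
\[
r_W:=\bigl(\abs{\ell-\pi_W}_b^2+y^2\bigr)^{1/2}.
\]
This is a Euclidean distance from $u$ to $A_W\times\{0\}$. For
$e\in E\cap W_k$ and $s\in k$, formula \eqref{eq:norm} gives
\begin{equation}\label{eq:restrict}
\norm{e+s\pi_W}^2=y^{-2/n}\bigl(\abs{e}_b^2+\abs{s}^2r_W^2\bigr).
\end{equation}
Hence there is a positive continuous function $c_W$ on $B$ such that
\begin{equation}\label{eq:height}
h_W(u,b)=c_W(b)\,y^{-m/n}\,r_W,\qquad m=\dim W.
\end{equation}

\subsection{Compactification of the fibre}
Let $L_W\colon k^n\times\R\to(k^n/W_k)\times\R$ be the quotient map. Since
$k^n/W_k=E/(E\cap W_k)$, the number $r_W$ is the length of $L_Wu$ in a
Euclidean norm depending only on $W$ and $b$. Using the standard quotient
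norm instead, we put
\[
\dir_W(u):=\frac{L_Wu}{\abs{L_Wu}},\qquad
\theta_W(u):=\frac{y}{\abs{L_Wu}}.
\]
Thus $\dir_W$ takes values in a sphere, and $\theta_W$ is its last
coordinate.

Embed $F$ in the product of $A\times[0,\infty)$ and all these spheres by
$u\mapsto(u,(\dir_Wu)_{W\in\cW})$, and let $T_0$ be the closure of the
image. This is an infinite analogue of the real models of subspace
arrangements \cite{DP}, \cite{Ga}. The projection $z\mapsto\bar z$ from
$T_0$ to $A\times[0,\infty)$ is proper, and the preimage of $F$ is $F$. Let
$T:=T_0\cup\{\infty\}$ be the one-point compactification, and put
\[
Z:=\{\infty\}\cup\{z\in T_0:\theta_W(z)=0\text{ for all }W\in\cW\}.
\]
The set $Z$ is closed, and $y=0$ on $Z\cap T_0$.

\begin{lemma}\label{lem:adm}
The triple $(T,Z,F)$ is admissible.
\end{lemma}

\begin{proof}
The preimage in $F$ of a small spherical cap under $\dir_W$ is convex. So
for each $(z,s)\in T_0\times(0,1]$ there is an open set $U\ni z$ in $T_0$
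of $\rho$-diameter less than $s$ such that $U\cap F$ is convex, with
Euclidean diameter less than $1$. The sets $U\times(s/2,2s)$ cover
$T_0\times(0,1]$. Take a locally finite open cover $\{V_i\}$ such that the
star of each point lies in one of these sets. Take a subordinate partition
of unity $\{\lambda_i\}$, and points $u_i\in F$ in the projection of $V_i$
to $T_0$. By convexity, the point $q_s(z):=\sum_i\lambda_i(z,s)u_i$ of $F$
satisfies
\[
\rho(q_s(z),z)<2s,\qquad\abs{q_s(z)-\bar z}\le1.
\]

It remains to deal with $\infty$. Put $N(u):=\abs{u-(\ell_0,0)}$ and
$e_s:=(\ell_0,1/s)$. Define $c_s\colon F\to F$ by
$c_s(u):=(1-\chi)u+\chi e_s$, where $\chi$ is the point of $[0,1]$ nearest
to $sN(u)-1$. The vectors from $(\ell_0,0)$ to $u$ and to $e_s$ make an
acute angle, so $N(c_su)\ge\min\{N(u),1/s\}/\sqrt2$. Therefore
$c_s\circ q_s$ extends continuously to $T\times[0,1]$, by $e_s$ at
$(\infty,s)$ for $s>0$ and by the identity at $s=0$. Follow this homotopy
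by a linear contraction of $F$, and reverse the parameter.
\end{proof}

\begin{lemma}\label{lem:cantor}
If $k=\R$, then $Z$ is a Cantor set.
\end{lemma}

\begin{proof}
Let $\psi\ne0$ be a linear form over $K$. On $Z\cap T_0$, the continuous
map $\dir_{\ker\psi}$ takes only two values. Its value at $z$ records the
sign of $\psi(\ell)$ for $(\ell,y)\in F$ near $z$.

These maps separate distinct points $z,z'$ of $Z\cap T_0$. If
$\bar z\ne\bar z'$, choose $\psi$ with opposite signs at the corresponding
points of $A$. Otherwise, for some $W$, the directions $\dir_Wz$ and
$\dir_Wz'$ are distinct unit vectors of $\R^n/W_\R$. Choose $\psi$
vanishing on $W$ and with opposite signs on them. Thus the locally compact
space $Z\cap T_0$ is totally disconnected, and so is its one-point
compactification $Z$.

Call $\ell\in A$ generic if it lies in no $A_W$. Such points are dense in
$A$. Each gives a point $(\ell,0)$ of $Z$, which depends continuously and
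injectively on $\ell$. Any $z\in Z\cap T_0$ is a limit of points
$(\ell_i,y_i)\in F$ with $\ell_i$ generic. As $\theta_W(\ell_i,y_i)\to0$
for every $W$, we also have $(\ell_i,0)\to z$. The point $\infty$ is a
limit of generic points as well. Hence $Z$ has no isolated point.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}
We construct a retraction $g\colon\cS\to X$ which preserves the fibres of
$p$, and then verify the hypotheses of Theorem~\ref{th:join}. Equivariant
retractions onto thick parts are well known \cite{Sa}. Here we give up
equivariance in order to keep the base coordinate fixed.

\subsection{Settings}
On the open set $\Omega:=\{\beta<1/2\}$, we put
\[
\chi_W:=\max\{0,1-2(\beta_W-\beta)\},\qquad
\lambda_W:=\chi_W\prod_{0\neq W'\subsetneq W}(1-\chi_{W'})
\]
for $W\in\cW$. These functions are locally Lipschitz, and locally only
finitely many are non-zero. By Lemma~\ref{lem:chain},
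\[
\sum_W\lambda_W=1-\prod_W(1-\chi_W)=1.
\]
If $\lambda_W(x)>0$, then $W$ is active at $x$ and is contained in every
subspace minimal at $x$. We consider the differential equation
\begin{equation}\label{eq:flow}
\dot u=\sum_W\lambda_W\,\bigl(u-(\pi_W,0)\bigr),\qquad\dot b=0
\end{equation}
on $\Omega$. It averages dilations of the half-space $F$, and $\dot y=y$.

We fix a compact set $B_0\subset B$. Below, $C$ denotes positive constants
which may depend on $B_0$ and on the data fixed in each statement, but not
on $x$ or on the varying subspace $W$.

\subsection{Proof of Theorem~\ref{th:main} (first step)}
We estimate the terms of \eqref{eq:flow}. For $b\in B_0$ we have
$\abs{u-(\pi_W,0)}\le Cr_W$. Put $u_0:=(\ell_0,1)$. By (R1),
\eqref{eq:height} and the triangle inequality,
\[
\hgt(W)\le Cc_W(b)\,r_W(u_0,b)\le Cc_W(b)\bigl(r_W(u,b)+\abs{u}\bigr).
\]
Hence, for every $W\in\cW$ of dimension $m$ and every
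$x=(u,b)\in F\times B_0$,
\begin{equation}\label{eq:basic}
\hgt(W)\le C\,h_W(x)\,y^{m/n}\Bigl(1+\frac{\abs{u}}{r_W}\Bigr).
\end{equation}

\begin{lemma}\label{lem:speed}
Fix $Y>0$. Suppose that $b\in B_0$, $y\le Y$, $\beta(x)\le0$, and $W$ is
active at $x$. Then $r_W\le Cy^{1/n}\abs{u}$.
\end{lemma}

\begin{proof}
We have $h_W(x)\le1$, so \eqref{eq:basic} gives
$\hgt(W)\le C_1y^{1/n}(1+\abs{u}/r_W)$. If $\hgt(W)\ge2C_1Y^{1/n}$, it
follows that $1/2\le C_1y^{1/n}\abs{u}/r_W$. For the finitely many other
$W$, formula \eqref{eq:height} gives $r_W\le Cy^{m/n}$.
\end{proof}

The next estimate is the arithmetic heart of the proof. It says that a
dilation which is not radial with respect to a given subspace is negligible
when seen from that subspace.

\begin{lemma}\label{lem:key}
Fix $W'\in\cW$. There is $y_0>0$ with the following property. Suppose that
$b\in B_0$, $y\le y_0$, $\beta(x)\le0$, and $W$ is active at $x$. If
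$W\not\subset W'$, then
\[
r_W\le Cy^{1/n}\abs{L_{W'}u}.
\]
\end{lemma}

\begin{proof}
Fix finitely many linear forms with coefficients in $\cO_K$ whose common
kernel is $W'$. One of them, say $\psi$, does not vanish on $W$. Put
$W'':=W\cap\ker\psi$. We have $\beta_W(x)<\beta_{W''}(x)+1/2$. For $W''=0$
this uses $\beta(x)\le0$. So $h_W(x)\le Ch_{W''}(x)$.

If $\eta$ spans the top exterior power of $W$, then its contraction
$i_\psi\eta$ spans that of $W''$. At a finite place,
$\norm{i_\psi\eta}_v\le\norm{\eta}_v$, because $\psi$ is integral. At an
archimedean place, $\norm{i_\psi\eta}_v/\norm{\eta}_v$ is the norm of the
restriction of $\psi$ to $W\otimes_KK_v$. For $v\neq v_0$ this is bounded,
since $b\in B_0$. Therefore $h_{W''}(x)\le C\norm{\psi|_{W_k}}\,h_W(x)$.
Computing the dual norm from \eqref{eq:restrict}, we obtain
\[
1\le C\norm{\psi|_{W_k}}
\le Cy^{1/n}\Bigl(1+\frac{\abs{\psi(\pi_W)}}{r_W}\Bigr).
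\]
As $\psi$ vanishes on $W'$, we have
\[
\abs{\psi(\pi_W)}\le\abs{\psi(\ell)}+Cr_W\le C(\abs{L_{W'}u}+r_W).
\]
Thus $1\le C_2y^{1/n}(1+\abs{L_{W'}u}/r_W)$. Choose $y_0$ with
$C_2y_0^{1/n}\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main} (second step)}
We now follow the trajectories.

\begin{lemma}\label{lem:mono}
Let $x(t)$, $0\le t\le t_1$, be a solution of \eqref{eq:flow} in $\Omega$.
Then $\beta(x(t))$ increases at rate at least $1/n$. If $W$ is minimal at
$x(t_1)$, then $y/r_W$ is constant on $[0,t_1]$.
\end{lemma}

\begin{proof}
Suppose that $V$ is minimal at time $t$. All subspaces contributing to
\eqref{eq:flow} at that time lie in $V$, so $L_V\dot u=L_Vu$ and
$\dot r_V=r_V$. By \eqref{eq:height},
\[
\frac{d}{dt}\beta_V=1-\frac{\dim V}{n}\ge\frac1n\quad\text{at time }t.
\]
The subspaces minimal at time $t$ form a chain, so these derivatives are
distinct. Just before $t$ only the smallest of them is minimal, and just
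after $t$ only the largest. Hence, apart from finitely many times, the
minimal subspace is unique, and it can only grow with time. This proves the
first assertion. It also shows that all subspaces contributing to
\eqref{eq:flow} during $[0,t_1]$ lie in $W$. So $\dot r_W=r_W$ throughout,
while $\dot y=y$.
\end{proof}

Let $\beta(x)\le0$. By Lemma~\ref{lem:mono}, the trajectory of $x$ stays in
$\{\beta\le0\}$ for time at most $n\abs{\beta(x)}$. During this time $y$ is
bounded above and below, and $\abs{\dot u}\le C\abs{u}$ by
Lemma~\ref{lem:speed}. So the trajectory remains in a compact subset of
$\Omega$, and it reaches $\{\beta=0\}$ at a unique point $g(x)$. Since
$\beta$ is strictly increasing along the flow on $\Omega$, this point
depends continuously on $x$. Putting $g(x):=x$ on $X$, we obtain a
retraction
\[
g\colon\cS=F\times B\to X,\qquad p\circ g=p.
\]
In particular $X$ is a finite-dimensional absolute retract.

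\begin{proposition}\label{prop:small}
The set $\{(u,fg(u,b)):u\in F,\ b\in B_0\}$ is asymptotic to the identity
of $Z$.
\end{proposition}

\begin{proof}
It suffices to consider $x=(u,b)$ with $\beta(x)<0$. Write
$g(x)=(u^*,b)$ and $u^*=(\ell^*,y^*)$. Along the trajectory, $dt=dy/y$. If
$y^*\le Y$, then Lemma~\ref{lem:speed} gives
\begin{equation}\label{eq:a}
\int\frac{\abs{\dot u}}{\abs{u}}\,dt\le C(y^*)^{1/n}.
\end{equation}
Fix $W'\in\cW$. The terms of \eqref{eq:flow} with $W\subset W'$ contribute
a multiple of $L_{W'}u$ to $L_{W'}\dot u$, and so do not change
$\dir_{W'}$. Lemma~\ref{lem:key} bounds the other terms. Hence, if
$y^*\le y_0$,
\begin{equation}\label{eq:b}
\abs{\dir_{W'}(u^*)-\dir_{W'}(u)}
\le C\int_0^{y^*}y^{1/n}\,\frac{dy}{y}\le C(y^*)^{1/n}.
\end{equation}
Finally let $W$, of dimension $m$, be minimal at $g(x)$. By
Lemma~\ref{lem:mono} and \eqref{eq:height}, we have
$h_W(x)(y^*/y)^{1-m/n}=h_W(g(x))\le1$. Substituting in \eqref{eq:basic}
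gives
\begin{equation}\label{eq:c}
\hgt(W)\,(y^*)^{1-m/n}\le C\Bigl(y+\abs{u}\,\frac{y}{r_W(x)}\Bigr)
\le C\abs{u}.
\end{equation}

Now take such points $x_i=(u_i,b_i)$ with $u_i\to z$ and $u_i^*\to z^*$ in
$T$. If $u_i$ is bounded, then $y_i^*$ is bounded by \eqref{eq:c}, and
$u_i^*$ is bounded by \eqref{eq:a}. If $u_i^*$ is bounded, then $u_i$ is
bounded by \eqref{eq:a}. So $z=\infty$ if and only if $z^*=\infty$.

Suppose that $z,z^*\in T_0$ and that one of them lies in $Z$. We claim that
$y_i^*\to0$. This is clear if $z^*\in Z$. Let $z\in Z$, and let $W_i$ be
minimal at $g(x_i)$. By (R1), after passing to a subsequence, either
$\hgt(W_i)\to\infty$ or $W_i$ is a fixed subspace $W$. In the second case
$y_i\to0$, and $y_i/r_W(x_i)\to0$ because $\theta_W(z)=0$. In both cases
\eqref{eq:c} proves the claim.

By \eqref{eq:a} we now have $\abs{u_i-u_i^*}\to0$, and by \eqref{eq:b} we
have $\dir_{W'}z=\dir_{W'}z^*$ for every $W'$. Therefore $z=z^*$.
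\end{proof}

\subsection{Proof of Theorem~\ref{th:main} (final step)}
We apply Theorem~\ref{th:join} to the inclusion
$(f,p)\colon X\to F\times B$, the retraction $g$, and the constant
homotopy. We use the visual compactification of $B$ and the triple of
Lemma~\ref{lem:adm}. Condition (J1) follows from Lemma~\ref{lem:bounded}.

For (J2), let $(u_i,b_i)\in X$ leave every compact set, with $b_i\in B_0$
and $u_i\to z\in T_0$. Then $z\notin F$, so $y_i\to0$. For each fixed $W$,
the inequality $\beta_W\ge0$ and \eqref{eq:height} show that
$\theta_W(u_i)$ is at most a constant times $y_i^{1-m/n}$. Hence $z\in Z$,
which proves (J2).

For the first set in (J3), let $u_i\to z$ and $u'_i\to z'$, with
$\abs{u_i-u'_i}\le C\min\{y_i,y'_i\}$ as in Lemma~\ref{lem:bounded}. One
sequence is bounded if and only if the other is. If $z\in Z\cap T_0$, then
$y_i\to0$, and
\[
\frac{\abs{L_Wu_i-L_Wu'_i}}{\abs{L_Wu_i}}\le C\theta_W(u_i)\to0
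\]
for every $W$. Thus $z'=z$. The case $z'\in Z$ is symmetric. The second set
is handled by Proposition~\ref{prop:small}, and the third lies in the
diagonal.

So $X$ has a controlled $\cZ$-compactification with corona
$Z\star\partial B$. This proves (1).

If $k=\R$, then $\dim B=\dim\cS-n$. By Borel and Serre \cite{BS},
$d=\dim\cS-(n-1)$. Hence $\partial B=S^{d-2}$, and (2) follows from
Lemma~\ref{lem:cantor}.

Let $n=2$. Then $F=\cS_{v_0}$ is the upper half-space model of the
hyperbolic plane or $3$-space, $B=\prod_{v\ne v_0}\cS_v$, and both $f$ and
$p$ are equivariant. The sets $A_W$ are the points of $\mathbb P^1(K)$ in
the ideal boundary $\mathbb P^1(k)=A\cup\{\infty\}$. A sequence in $F$
converges in $T$ if and only if it converges in the closed ball and, when
the limit lies in $\mathbb P^1(K)$, its direction of approach converges.
The limit lies in $Z$ exactly when it is an ideal point and this direction,
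if relevant, is tangent to the boundary. Each $\gamma\in\Gamma$ is a
diffeomorphism of the closed ball which permutes $\mathbb P^1(K)$. So it
extends to a homeomorphism of $T$ preserving $Z$. This gives (J4), and
proves (3).\qed

\section{Proof of Theorem~\ref{th:ext}}\label{sec:ext}
We use the boundary swapping theorem \cite{Bes},
\cite[Theorem 1.3]{GM}. It says that the boundary of a $\cZ$-structure, or
of an $E\cZ$-structure, can be attached to any proper metric absolute
retract on which the group acts properly, cocompactly and isometrically,
giving a structure of the same kind.

\begin{proof}[Proof of Theorem~\ref{th:ext}]
The group $N$ has a finite classifying complex, being torsion-free with a
$\cZ$-structure. Let $F$ be the universal cover, and let $T=F\cup Z$ be
given by boundary swapping. Then $(T,Z,F)$ is admissible, and any set of
pairs at bounded distance in $F$ is asymptotic to the identity.

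As $N$ acts freely on $X$, there are $N$-maps $f\colon X\to F$ and
$g_0\colon F\to X$, and an $N$-homotopy from the identity of $X$ to $g_0f$.
Let $b_0$ be the given vertex of $B$, and fix $x_0\in X$. The complex $B$
is uniformly contractible. So, by induction over the $N$-orbits of
simplices, there is a continuous bornologous $N$-map $p\colon X\to B$ with
$\sup_{\gamma\in G}d(p\gamma x_0,\gamma b_0)<\infty$. Then
$d(p\gamma x,\gamma px)$ is bounded uniformly in $\gamma$ and $x$.

Put $X(b,r):=\{x:d(px,b)\le r\}$. For large $r$, these sets are non-empty
for all $b$. Since $B$ is locally finite, the set
$\{\gamma:d(\gamma b_0,b_0)\le r\}$ is a finite union of left cosets of
$N$. It is closed under inversion, so it is also a finite union of right
cosets. Hence $X(b_0,r)$ lies in an $N$-cocompact set. Conversely, $p$ is
bounded on each $N$-cocompact set.

The homotopy above moves $X(b_0,r)$ within an $N$-cocompact set, and ends
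with a map which factors through the contractible space $F$. The set
$g_0(F)$ is also $N$-cocompact. Translating by $G$, we conclude:
\begin{itemize}
\item[$(*)$] For each $r$ there is $r'$ such that the inclusion
$X(b,r)\to X(b,r')$ is null-homotopic for every $b\in B$.
\end{itemize}

The diagonal action of $N$ on the finite-dimensional complex $F\times B$ is
free. Induction over the orbits of cells, using $(*)$, gives an $N$-map
$g\colon F\times B\to X$ with $d(pg(u,b),b)$ bounded. The same induction on
$X\times[0,1]$ gives an $N$-homotopy $H$ from the identity to
$g\circ(f,p)$ with $d(pH_sx,px)$ bounded. This is (J1).

For (J2) and (J3), we may take $B_0$ to be a ball about $b_0$. Then $N$
acts cocompactly on $p^{-1}(B_0)$ and on $F\times B_0$. Since all the maps
are $N$-equivariant, $f$ is proper on $p^{-1}(B_0)$, and each set in (J3)
consists of pairs at bounded distance. Theorem~\ref{th:join} now proves the
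first assertion.

The last hypothesis of the second assertion means that for $\gamma\in G$
there is a homeomorphism $\alpha_\gamma$ of $Z$ such that $n_iu\to z$
implies $\gamma n_i\gamma^{-1}u\to\alpha_\gamma(z)$, for $n_i\in N$ and
$u\in F$. The identity $f(\gamma n_ix)=\gamma n_i\gamma^{-1}f(\gamma x)$,
applied to $x$ in a compact set, then gives (J4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
In (1), (2) and (3) the group has a finite classifying complex, by
\cite[Chapter 7]{Ge} and \cite{BS2}. Let $X$ be its universal cover. For
(1), let $B$ be the universal cover of a finite classifying complex of $Q$,
compactified by boundary swapping. For (2), let $B$ be the Bass--Serre
tree, which is locally finite.

For (3), let $B$ be the barycentric subdivision of the product of the
Bruhat--Tits buildings at the primes in $S$, with the visual boundary of
its CAT(0) metric. The action is cocompact by strong approximation. The
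stabilizer of the standard vertex has finite index in $\SL_n(\cO_K)$, so
Theorem~\ref{th:main} applies to it.

For (4), recall that every virtually polycyclic group $G$ acts properly and
cocompactly on a contractible simplicial complex \cite{Lu}. We show by
induction on $h$ that any such complex can be compactified by $S^{h-1}$ to
an $E\cZ$-structure. The case $h=0$ is trivial. If $h>0$, then $G$ has a
normal subgroup $N\cong\Z^j$ with $j\ge1$. Its automorphisms extend to the
visual boundary $S^{j-1}$ of $\R^j$. Apply Theorem~\ref{th:ext} with $B$ a
complex for $G/N$. The resulting boundary is
$S^{j-1}\star S^{h-j-1}=S^{h-1}$.
\end{proof}

\end{document}
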